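\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{The geodesic X-ray transform on simple $C^{1,1}$ manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a simple manifold of any dimension with a $C^{1,1}$ metric, the geodesic X-ray transform is injective on $L^2$ functions and solenoidally injective on $L^2$ tensor fields of every order. This is the lowest H\"older regularity that guarantees uniqueness of geodesics. We also obtain a support theorem. The proofs rest on analytic regularity and unique continuation for transport equations with Lipschitz coefficients.
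\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

\subsection{Background and related work}

The geodesic X-ray transform records the integrals of a function or a symmetric tensor field over the maximal geodesics of a compact Riemannian manifold $(M,g)$ with boundary. For functions and for $2$-tensors it is the linearization of isotropic and anisotropic travel time tomography, respectively. The basic question is whether it is injective, up to the natural gauge, on simple manifolds. We refer to \cite{PSU23} for background.

For smooth metrics the answer is known. Injectivity on functions goes back to \cite{Muk77}. Tensor fields of all orders were treated in nonpositive curvature in \cite{PeSh88} and on simple surfaces in \cite{PSU13}. The case of smooth tensor fields on smooth simple manifolds of any dimension was settled recently in \cite{TT26}. Support theorems are available for analytic simple metrics \cite{Kri09,KS09}, and local results at strictly convex boundary points for smooth metrics \cite{UV16,TT26,LG26}. The local results can be iterated along a strictly convex foliation, but in dimensions $n\ge3$ a simple manifold need not have one \cite{Ama26}.

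In geophysics neither the background metric nor the unknown is smooth, and one would like to know how much regularity is needed. The natural threshold for the metric is $C^{1,1}$. At this level the Christoffel symbols are Lipschitz, whereas for $C^{1,\alpha}$ metrics with $\alpha<1$ the initial data need not determine a geodesic. For $C^{1,1}$ metrics, injectivity on Lipschitz functions was proved in \cite{IK23}, and a result for tensor fields under a sign condition on the curvature in \cite{IK24}. Discontinuous unknowns have required many more derivatives of the metric. Injectivity on $L^2$ was obtained for $g\in C^{n+8}$ in \cite{IKL23}, and on $L^p$, $1<p<\infty$, for $g\in C^{5,\alpha}$ in \cite{KMS26}. Both works invert the normal operator $I^*I$ modulo a smoothing term, and the derivatives are spent on the remainder.

\subsection{Main results}

We prove injectivity on $L^2$ at the threshold $C^{1,1}$, in all dimensions and for tensor fields of all orders.

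\begin{definition}\label{def_simple}
Let $n\ge2$, let $g$ be a $C^{1,1}$ Riemannian metric on $\R^n$, and let $M$ be the closure of a bounded domain with smooth boundary. We call $(M,g)$ \emph{simple} if
\begin{enumerate}
\item[(i)] $\p M$ has positive definite second fundamental form,
\item[(ii)] every nonconstant geodesic leaves $M$ in finite time, and
\item[(iii)] the map $(x,v)\mapsto(x,\exp_xv)$ is bi-Lipschitz near every $(x,v)$ for which the segment $\{\exp_x(tv):0\le t\le1\}$ lies in $M$.
\end{enumerate}
\end{definition}

For $C^2$ metrics, (iii) says that there are no conjugate points. Thus every manifold that is simple in the sense of \cite[Definition 1.1]{KMS26} is covered. The article \cite{IK23} uses a different formulation, in terms of the index form.

We identify a symmetric $m$-tensor field $f$ with the homogeneous polynomial $f(x,v)=f_{i_1\dots i_m}(x)v^{i_1}\cdots v^{i_m}$. If $f\in L^2$, then
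\[
I_mf(\gamma)=\int f(\gamma(t),\dot\gamma(t))\,\mathrm dt
\]
is defined for almost every maximal unit speed geodesic $\gamma$ of $M$. The geodesic vector field is
\[
X=v\cdot\p_x-\Gamma(x)(v,v)\cdot\p_v,
\]
and $Xh$ is the polynomial corresponding to the symmetrized covariant derivative $d^sh$.

\begin{theorem}\label{thm_main1}
Let $(M,g)$ be a simple manifold with $C^{1,1}$ metric. If $f\in L^2(M)$ and $I_0f=0$, then $f=0$.
\end{theorem}

\begin{theorem}\label{thm_main2}
Let $(M,g)$ be a simple manifold with $C^{1,1}$ metric, and let $f$ be a symmetric $m$-tensor field in $L^2(M)$, where $m\ge1$. If $I_mf=0$, then $f=d^sh$ for a symmetric $(m-1)$-tensor field $h\in H^1_0(M)$.
\end{theorem}

Both statements follow from a partial data result. Let $M_1$ be the open neighborhood of $M$ given by Lemma \ref{lemma_collar}, and let $\varphi_t$ be the geodesic flow. Extend $f$ by zero and put
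\begin{equation}\label{def_u}
u(x,v)=\int_{t<0}f(\varphi_t(x,v))\,\mathrm dt,\qquad (x,v)\in TM_1\setminus0,
\end{equation}
where we integrate until the geodesic leaves $M_1$. The function $u$ is in $L^2_{\mathrm{loc}}$, is positively homogeneous of degree $m-1$ in $v$, and solves $Xu=f$. By a \emph{family of geodesics} we mean an open subset of $TM_1\setminus0$ that is invariant under the geodesic flow in $M_1$ and under positive dilations of $v$.

\begin{theorem}\label{thm_main3}
Let $(M,g)$ be a simple manifold with $C^{1,1}$ metric, and let $\mathcal F$ be a connected family of geodesics containing a geodesic that misses $M$. Let $m\ge0$, and suppose that $f\in L^2$ satisfies $I_mf=0$ almost everywhere on $\mathcal F$. Then near each point of $\mathcal F$ the function $u$ is a homogeneous polynomial of degree $m-1$ in $v$ with $H^1$ coefficients (zero if $m=0$). In particular, if $m=0$, then $f$ vanishes on the union of the geodesics in $\mathcal F$.
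\end{theorem}

\begin{remark}
These are uniqueness results for the linear problem. We prove no stability estimate, and we do not address nonlinear boundary rigidity. Our method also does not reach the range $1<p<2$, which \cite{KMS26} covers for $C^{5,\alpha}$ metrics.
\end{remark}

Let us describe the proof. A Lipschitz flow does not transport wave front sets, so we do not attempt microlocal analysis along long geodesics. Instead we study the closed set of points near which $u$ is not polynomial in $v$. If this set is nonempty, a Baire category argument and condition (iii) produce a geodesic that meets it at exactly one point. We exclude this with two local results.

The first says that if $u$ is polynomial near both ends of a short geodesic, then $u$ is analytic in $v$ in between. We estimate $N$ derivatives in $v$ by logarithmic convexity, localizing around the geodesic with a Gaussian weight $e^{N\Phi}$. The main difficulty is that differentiating this weight along a Lipschitz flow produces a rough potential of size $N$, while the convexity argument only absorbs potentials of size $\sqrt N$. However, the potential enters only through its variance. We bound this variance by the Laplacian of the logarithm of the weighted norm with respect to a linear tilt of $\Phi$, and then average over tilts.

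The second result is a Holmgren type theorem. It propagates the property of being polynomial across a hypersurface, using only directions close to one tangent vector. We lift the equation to the bundle of pairs of vectors, where a complex direction $\zeta e_1+e_2$ enters through a constant parameter $\zeta$. A Fourier transform in $\zeta$ gives a Schr\"odinger type equation, for which we prove a Carleman estimate.

The plan of reducing tensor tomography to two local statements on phase space is that of \cite{TT26} in the smooth case, although we use no results from that work. Carleman weights in the vertical frequency were introduced in \cite{PS23}. Sweeping a support with geodesics goes back to \cite{BQ87,Kri09}. The convexity method is from \cite{AN67}, and the use of linear tilts to handle rough potentials is inspired by \cite{Wol92}.

\subsection{Organization of article}

Section \ref{sec_proofs} derives the main theorems from the two local results, which are proved in Section \ref{sec_technical}. Appendix \ref{sec_geodesics} collects elementary facts about Lipschitz geodesic flows.

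\section{Proofs of the main results}\label{sec_proofs}

We may assume that all functions are real and, after modifying $g$ outside a neighborhood of $\overline{M_1}$, that $\Gamma$ is bounded and Lipschitz on $\R^n$. Balls and norms of vectors are Euclidean. Throughout, $f$ is a homogeneous polynomial of degree $m$ in $v$ with $L^2$ coefficients. We say that $u$ is \emph{polynomial} in an open set if $\p_v^\alpha u=0$ there for all $|\alpha|=m$.

\begin{proposition}\label{prop_analytic}
There is $\delta>0$, depending only on $n$ and $\Gamma$, with the following property. Let $z(s)=(x(s),v(s))$, $|s|\le1$, be an orbit of $X$ with $|v(s)|<\delta$. Suppose that $u\in L^2$ solves $Xu=f$ near this curve and is polynomial near $z(1)$ and $z(-1)$. Then there is a ball $\Omega\ni x(0)$ such that $v\mapsto u(\cdot,v)$ extends to a holomorphic $H^1(\Omega)$-valued function near $v(0)$.
\end{proposition}

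\begin{proposition}\label{prop_holmgren}
Let $\Omega\ni x_0$ be open, and let $u$ be a solution of $Xu=f$ that is homogeneous of degree $m-1$ and holomorphic near $v_0\ne0$ with values in $H^1(\Omega)$. Suppose that $u$ is polynomial over an open ball $B\subset\Omega$, that $x_0\in\p B$, and that $v_0$ is tangent to $\p B$ at $x_0$. Then $u$ is polynomial near $(x_0,v_0)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm_main3}]
Call $z\in\mathcal F$ \emph{regular} if $u$ is polynomial near $z$, and \emph{singular} otherwise. Since $I_mf=0$ on $\mathcal F$, Lemma \ref{lemma_collar} shows that $u=0$ at points of $\mathcal F$ lying outside $M$. Hence the singular set is closed in $\mathcal F$ and lies over $M$. Let $\mathcal G\subset\mathcal F$ be the set of points whose whole orbit in $M_1$ is regular. It is nonempty and invariant under the flow and under dilations, and it is open by Lemma \ref{lemma_collar}. We will show that $\mathcal G=\mathcal F$. This suffices, since Proposition \ref{prop_analytic} and homogeneity then give the $H^1$ regularity.

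Suppose that $\mathcal G\ne\mathcal F$. Then the boundary $\p\mathcal G$ relative to $\mathcal F$ is nonempty and locally compact. For $z\in\p\mathcal G$, let $t_1(z)\le t_2(z)$ be the first and last times at which $\varphi_t(z)$ is singular. The function $t_1$ is lower semicontinuous and $t_2$ is upper semicontinuous. By Baire's theorem they have a common point of continuity $z_0\in\p\mathcal G$. Put $s_j=t_j(z_0)$.

\smallskip
\emph{Step 1: $s_1=s_2$.} Suppose that $s_1<s_2$. The corresponding segment lies in $M$. By (iii) and invariance of domain, the positions
\[
y=(y_1,y_2)=(\gamma(s_1),\gamma(s_2))
\]
are bi-Lipschitz coordinates near $z_0$. Write $\gamma_y$ for the geodesic with coordinates $y$. There is $\eps>0$ such that for $j=1,2$ and $|t-s_j|\le\eps$, the map $y\mapsto\gamma_y(t)-y_j$ has Lipschitz constant at most $1/20$.

Take a point $y^0\in\mathcal G$ very close to $z_0$, and the largest open ball in the $y$ coordinates that is centered at $y^0$ and contained in $\mathcal G$. Its boundary contains a point $y^*\in\p\mathcal G$, and we may assume that $|t_j(y^*)-s_j|<\eps/2$. Write $y^0-y^*=(\nu_1,\nu_2)$ and $\gamma^*=\gamma_{y^*}$. We treat the case $|\nu_2|\ge|\nu_1|$. In the other case one argues in the same way with the last singular time.

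For $|t-s_1|\le\eps$ and $0\le\sigma\le1$, the contraction principle gives a point $y=y(t,\sigma)$, continuous in $(t,\sigma)$, with
\[
\gamma_y(t)=\gamma^*(t),\qquad y_2=y_2^*+\sigma\nu_2,\qquad |y_1-y_1^*|\le\tfrac{\sigma}{10}|\nu_2|.
\]
If $\sigma>0$, then
\[
|y-y^0|^2\le\big(|\nu_1|+\tfrac\sigma{10}|\nu_2|\big)^2+(1-\sigma)^2|\nu_2|^2<|\nu_1|^2+|\nu_2|^2,
\]
so $y(t,\sigma)\in\mathcal G$. Thus $\omega(t,\sigma)=(\gamma^*(t),\dot\gamma_{y(t,\sigma)}(t))$ is regular for $\sigma>0$.

Let $t^*=t_1(y^*)$. Near $\omega(t^*,1)$ we have $u=h$, where $h$ is a polynomial in $v$ defined over a ball $\Omega\ni\gamma^*(t^*)$. The identity $Xh=f$ is polynomial in $v$, so it holds on $\Omega\times\R^n$. Now take $t<t^*$ close to $t^*$. The path $\sigma\mapsto\omega(t,\sigma)$, $0\le\sigma\le1$, lies in one fiber and consists of regular points. Along this path the germs at $\gamma^*(t)$ of the coefficients of $u$ are locally constant, and at $\sigma=1$ they are those of $h$. Hence $u=h$ near $\omega(t,0)$. Since $X(u-h)=0$, it follows that $u=h$ near $\omega(t^*,0)$. But this point is singular, which is a contradiction.

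\smallskip
\emph{Step 2: there is no singular point.} By Step 1 and invariance, we may assume that $z_0=(x_0,v_0)$ is the only singular point on its orbit $(\gamma,\dot\gamma)$, and that $v_0$ is as small as we like. By Proposition \ref{prop_analytic} and homogeneity, $u$ is analytic in $v$, with values in $H^1$, on a product of balls $\Omega\times\Omega'\ni z_0$. By analyticity the singular set in this product has the form $K\times\Omega'$, where $K$ is closed in $\Omega$ and $x_0\in K$.

Fix $t_0>0$ so that the orbit stays in $\Omega\times\Omega'$ for $|t|\le t_0$. Then $\gamma(\pm t_0)\notin K$. Choose a geodesic $\tilde\gamma$ from $\mathcal G$ very close to $\gamma$. The distance from the arc $\tilde\gamma([-t_0,t_0])$ to $K$ is positive and at most $|\tilde\gamma(0)-x_0|$. It is therefore attained at some $x_1\in K$ and some interior time $t'$. The open ball with center $\tilde\gamma(t')$ and with $x_1$ on its boundary lies in $\Omega\setminus K$. The vector $\dot{\tilde\gamma}(t')\in\Omega'$ is orthogonal to $x_1-\tilde\gamma(t')$. Proposition \ref{prop_holmgren} gives $x_1\notin K$, a contradiction.
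\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_main1} and \ref{thm_main2}]
Apply Theorem \ref{thm_main3} with $\mathcal F=TM_1\setminus0$. If $m=0$, then $u=0$ and $f=Xu=0$. If $m\ge1$, the local polynomials agree because $\R^n\setminus\{0\}$ is connected. Thus $u=h$ for a symmetric $(m-1)$-tensor field $h\in H^1_{\mathrm{loc}}(M_1)$. Since $h=0$ outside $M$, we have $h\in H^1_0(M)$ and $d^sh=f$.
\end{proof}

\section{Technical results}\label{sec_technical}

We use the standard semiclassical calculus \cite{Zwo12} and the Calder\'on commutator theorem \cite{CM78}, \cite[Section 3.6]{Tay91}: if $P$ is a pseudodifferential operator with symbol in $S^1_{1,0}$ and $c$ is Lipschitz, then
\begin{equation}\label{calderon}
\|[P,c]\|_{L^2\to L^2}\le C_P\operatorname{Lip}(c).
\end{equation}

\subsection{Moving coordinates and a commutator estimate}

Let $z(s)$ be an orbit with $|v(s)|<\delta$, and let $0<\ell\le\delta$. Put
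\[
U(s,y,p)=u(x(s)+\ell y,\,v(s)+\ell p),
\]
and define $f_\ell$ from $f$ in the same way. The equation $Xu=f$ becomes
\begin{equation}\label{moving}
LU=f_\ell,\qquad L=\p_s+p\cdot\p_y+F\cdot\p_p,
\end{equation}
where
\[
F=\ell^{-1}\big[\Gamma(x(s))(v(s),v(s))-\Gamma(x(s)+\ell y)(v(s)+\ell p,v(s)+\ell p)\big].
\]
The components of $Z=(y-sp,p)$ are annihilated by $\p_s+p\cdot\p_y$. We work in $|s|\le2$, $|Z|\le3R$, where $R\ge1$ will be chosen later. In Sections 3.1--3.3, constants $C$ may depend on $n,\Gamma,R$ but not on $\delta,\ell$ or the integer $N$ below. Constants $C_0$ do not depend on $R$ either. We always take $\delta$ small in terms of $R$.

The coefficient $F$ is quadratic in $p$ and vanishes at $y=p=0$. Directly from its definition,
\begin{equation}\label{Fbounds}
\operatorname{Lip}_{y,p}(F)+\operatorname{Lip}_{s,y,p}(\p_pF)+\operatorname{Lip}_{s,y}(\p_p^2F)\le C\delta .
\end{equation}
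The Lipschitz constant of $F$ itself in $s$ is only $O(\delta^3/\ell+\delta)$. This is not bounded as $\ell\to0$.

For an integer $N\ge1$, write $D=-i\p$ and
\[
\eta=D_p/N,\qquad\Lambda=(1+|\eta|^2)^{1/2},\qquad q=\eta/\Lambda^2 .
\]
Then
\begin{equation}\label{conj}
\Lambda^Np\,\Lambda^{-N}=p-iq .
\end{equation}
Let $\Op$ denote Weyl quantization in $p$ with semiclassical parameter $1/N$. The variables $s,y$ are parameters. A symbol $c(s,y,p,\eta)$, supported in a fixed bounded set of $(y,p)$, is called \emph{small of order $k$} if
\[
|\p_p^\alpha\p_\eta^\beta c|+|\nabla_y\p_p^\alpha\p_\eta^\beta c|\le C_{\alpha\beta}\,\delta\,\Lambda^{k-|\beta|}.
\]

\begin{lemma}\label{lemma_commutator}
Let $a,b$ be real symbols, small of orders $0$ and $1$, and suppose that also $|\p_s\p_p^\alpha\p_\eta^\beta a|\le C_{\alpha\beta}\delta\Lambda^{-|\beta|}$. Put
\[
S_0=-q\cdot D_y,\qquad S=S_0+N\Op(a),\qquad A=-p\cdot\p_y+iN\Op(b).
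\]
Then for Schwartz functions $W(y,p)$, and for compactly supported $W\in H^1$,
\[
\mathcal C(W):=\langle(\p_sS)W,W\rangle+2\re\langle SW,AW\rangle\ge\frac1{4N}\|\Lambda^{-1}D_yW\|^2-\frac3{2N}\|S_0W\|^2-C\delta N\|W\|^2 .
\]
\end{lemma}

\begin{proof}
By density we may take $W$ to be Schwartz. Since $S$ is symmetric and $A$ is skew-symmetric, $\mathcal C$ is the quadratic form of $\p_sS+[S,A]$. We have $\p_{\eta_k}q_j=\Lambda^{-2}\delta_{jk}-2q_jq_k$, and hence
\[
[S_0,-p\cdot\p_y]=N^{-1}\big(\Lambda^{-2}|D_y|^2-2S_0^2\big).
\]
A commutator in the $p$ calculus gains a factor $1/N$ and one order in $\eta$. A commutator with $D_y$ differentiates a symbol once in $y$. Since $q$ has order $-1$, each of
\[
\p_sS,\qquad[S_0,iN\Op(b)],\qquad[N\Op(a),p\cdot\p_y],\qquad[N\Op(a),iN\Op(b)]
\]
has the form $NT_0+T_1\cdot\Lambda^{-1}D_y$ with $\|T_0\|+\|T_1\|\le C\delta$. The claim follows from Cauchy's inequality and $\|S_0W\|\le\|\Lambda^{-1}D_yW\|$.
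\end{proof}

\subsection{Smoothness in the velocity variable}

\begin{lemma}\label{lemma_smooth}
Under the assumptions of Proposition \ref{prop_analytic}, with $\delta$ small, there is a neighborhood of $z([-1,1])$ in which $\p_v^\alpha u\in H^1_{\mathrm{loc}}$ for every $\alpha$.
\end{lemma}

\begin{proof}
We show by induction on $N\ge1$ that, near any segment satisfying the assumptions, $\p_v^\alpha u\in L^2$ for $|\alpha|\le N$ and $\nabla_x\p_v^\alpha u\in L^2$ for $|\alpha|\le N-1$. The assumptions persist when the segment is slightly moved or prolonged. This gives a neighborhood independent of $N$, and allows us to use the induction hypothesis on a slightly longer segment.

Take $\ell=\delta$. Then $F$ is also Lipschitz in $s$ with constant $C\delta$. Multiply $F$ by a fixed cutoff in $(y,p)$ equal to one near the origin. Define $S$ and $A$ with
\[
a=-\big((q\cdot\p_p)F\big)\cdot\eta,\qquad b=-F\cdot\eta .
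\]
Then $L=\p_s-A-\frac12\operatorname{div}_pF$. Moreover, for fixed $N$ and $k$,
\begin{equation}\label{conjk}
\Lambda^kL\Lambda^{-k}=L-\tfrac kNS+\text{an operator of order $-1$ in $p$}.
\end{equation}

\emph{An a priori estimate.} Let $W$ be compactly supported in $|s|<2$, with $W$, $\Lambda^{-1}D_yW$ and $(\p_s-A-S)W$ in $L^2$. With $\kappa=10^{-3}$ we claim that
\begin{equation}\label{apriori}
\kappa N\|e^{\kappa Ns^2}W\|^2+\frac1{4N}\|e^{\kappa Ns^2}\Lambda^{-1}D_yW\|^2\le4\|e^{\kappa Ns^2}(\p_s-A-S)W\|^2,
\end{equation}
where the norms are taken in $(s,y,p)$. By cutting off at infinity and using Friedrichs' lemma, we may assume that $W\in C_c^\infty$. Put $\tilde W=e^{\kappa Ns^2}W$, $\tilde S=S+2\kappa Ns$ and $r=(\p_s-A-\tilde S)\tilde W$. Then
\[
\frac{\mathrm d}{\mathrm ds}\langle\tilde S\tilde W,\tilde W\rangle=\mathcal C(\tilde W)+2\kappa N\|\tilde W\|^2+2\|\tilde S\tilde W\|^2+2\re\langle\tilde S\tilde W,r\rangle .
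\]
We also have $\|S_0\tilde W\|^2\le\frac76\|\tilde S\tilde W\|^2+7(4\kappa+C\delta)^2N^2\|\tilde W\|^2$. Integrating in $s$ and applying Lemma \ref{lemma_commutator} gives \eqref{apriori} for small $\delta$, uniformly in $N$.

\emph{Localization.} Let $U_1$ be $U$ times a smooth cutoff to a thin neighborhood of the axis $y=p=0$, and times a cutoff in $s$ that equals one near $[-1,1]$ and varies only where $u$ is polynomial. By the induction hypothesis, $w=\Lambda^{N-1}U_1$ is in $L^2$, and so is $\Lambda^{-1}D_yw$ if $N\ge2$. Also $\Lambda^{N-1}LU_1\in L^2$, and all $p$-derivatives of $LU_1$ are in $L^2$ near the axis.

Transporting a cutoff with the flow gives a Lipschitz function $\chi$ with $L\chi=0$, equal to one near the axis and supported very close to it. Put $V=\chi w$. We claim that
\begin{equation}\label{Veq}
\Lambda\big(L-\tfrac{N-1}NS\big)V\in L^2 .
\end{equation}
By \eqref{conjk}, pseudolocality and the product rule, it is enough to show that $\Lambda[S,\chi]w\in L^2$ when $N\ge2$. The operator $\Lambda[\Op(a),\chi]=[\Lambda\Op(a),\chi]-[\Lambda,\chi]\Op(a)$ is bounded by \eqref{calderon}. Next,
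\[
[q\cdot D_y,\chi]w=[q,\chi]\cdot D_yw+q\cdot\big((D_y\chi)w\big).
\]
The operator $\pi=\Lambda q$ has order zero, and
\[
\Lambda[q,\chi]\Lambda=[\pi\Lambda,\chi]-\pi[\Lambda,\chi]-[\Lambda,\chi]\pi
\]
is bounded by \eqref{calderon}. This proves \eqref{Veq}. Using \eqref{conjk} again, we get $(L-S)\Lambda V\in L^2$.

\emph{Regularization.} The operator
\[
T_\eps=\big(1+\eps^2|D_y|^2+\eps^2|D_p+sD_y|^2\big)^{-1/2}
\]
commutes with $\p_s+p\cdot\p_y$, $\Lambda$ and $S_0$. By \eqref{calderon} and scaling, $\|[T_\eps^{-1},c]\|\le C\eps\operatorname{Lip}(c)$. Since $\eps T_\eps\p_p$ is uniformly bounded,
\[
\big\|T_\eps(\p_p\cdot F)T_\eps^{-1}-\p_p\cdot F\big\|=\big\|T_\eps\p_p\cdot[F,T_\eps^{-1}]\big\|\le C\delta .
\]
Here $\p_p\cdot F$ is the operator $w\mapsto\operatorname{div}_p(Fw)$. The terms of order zero in $L-S$ are, modulo order $-1$, finite sums of Lipschitz functions times Fourier multipliers. Conjugation by $T_\eps$ changes these sums by $O_N(\eps)$ in norm. Thus $W=T_\eps\Lambda V$ satisfies
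\[
\|(\p_s-A-S)W(s)\|\le(C\delta+C_N\eps)\|W(s)\|+\rho(s),
\]
where $\rho\in L^2$ does not depend on $\eps$. We may apply \eqref{apriori} to $W$ and absorb the first term, for $\delta$ small independently of $N$. Letting $\eps\to0$ gives $\Lambda V,D_yV\in L^2$. Since $\chi=1$ near the axis, ellipticity of $\Lambda^{N-1}$ in $p$ completes the induction.
\end{proof}

\subsection{Analyticity in the velocity variable}

For $\varrho>0$ put
\[
[U(s)]_\varrho=\max_{|\alpha|\le N}N^{-|\alpha|}\|\p_p^\alpha U(s)\|_{L^2(|Z|<\varrho)},\qquad[U]_\varrho=\sup_{|s|\le1}[U(s)]_\varrho .
\]
The next estimate is uniform in the scale $\ell$. It is the main step of the article.

\begin{lemma}\label{lemma_threeball}
One can choose $R$, and then $\delta$, so that the following holds. Let $0<\ell\le\delta$, let $N\ge\max(4,1/\delta)$ be even, and suppose that $Xu=f$ and $\p_v^\alpha u\in H^1$ for all $\alpha$ near the set corresponding to $|s|\le1$, $|Z|\le2R$. Then
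\[
[U]_1\le8^{-N}[U]_{2R}+C^NG,\qquad\text{where }G=[U(1)]_{2R}+[U(-1)]_{2R}+[f_\ell]_{2R}.
\]
\end{lemma}

\begin{proof}
We may assume that $[U]_{2R}>0$.

\emph{Step 1: the weighted equation.} Choose a smooth function $\chi(Z)$, equal to one for $|Z|\le R$ and supported in $|Z|<2R$, with $|\p^\alpha\chi|\le(C_0N)^{|\alpha|}$ for $|\alpha|\le N+1$; see \cite[Theorem 1.4.2]{Hor1}. For $\mu\in\R^{2n}$ with $|\mu|<1$, put
\[
\Phi=-|Z|^2+\mu\cdot Z,\qquad W=\Lambda^N(e^{N\Phi}\chi U),\qquad\beta=F\cdot\p_p\Phi .
\]
Since $N$ is even, $W$ is supported in $|Z|<2R$. The map $s\mapsto W(s)$ is continuous in $H^1$ and $C^1$ in $L^2$. By \eqref{moving},
\[
(L-N\beta)(e^{N\Phi}\chi U)=r_0:=e^{N\Phi}\big(\chi f_\ell+(F\cdot\p_p\chi)U\big).
\]
The norm $\|\Lambda^Nw\|$ is within a factor $C_0^N$ of $\max_{|\alpha|\le N}N^{-|\alpha|}\|\p_p^\alpha w\|$. Cauchy's estimates give $|\p_p^\alpha e^{\pm N\Phi}|\le N^{|\alpha|}e^{\pm N\Phi+C_0N(1+|Z|)}$ for $|\alpha|\le N$. Hence for large $R$ the Leibniz rule yields
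\begin{gather}
C_0^{-N}[U(s)]_1\le\|W(s)\|\le C_0^N[U(s)]_{2R},\label{Wbounds}\\
\|\Lambda^Nr_0(s)\|\le E:=C_0^N\big(e^{-NR^2/2}[U]_{2R}+[f_\ell]_{2R}\big).\notag
\end{gather}

Conjugate the equation by $\Lambda^N$, using \eqref{conj} and the fact that $F$ and $\beta$ are polynomials in $p$. Define real symbols $a,b$ by
\[
\beta(p-iq)-iF(p-iq)\cdot\eta=\beta(p)+a+ib,
\]
and cut them off outside a neighborhood of $|Z|\le2R$. They are small of orders $0$ and $1$. Before the cutoff,
\[
a=-\big((q\cdot\p_p)F\big)\cdot\eta-\tfrac12(q\cdot\p_p)^2\beta .
\]
This involves only $\p_pF$ and $\p_p^2F$, so by \eqref{Fbounds} the symbol $a$ satisfies the condition on $\p_sa$ in Lemma \ref{lemma_commutator}. Passing to Weyl quantization costs an operator of norm $C\delta$. We obtain
\begin{equation}\label{Weq}
\p_sW=(A+S+N\beta)W+r,\qquad\|r\|\le C\delta\|W\|+E .
\end{equation}
The real function $\beta$ vanishes at $Z=0$ and has Lipschitz constant $C\delta$ in $Z$. We will never differentiate it in $s$.

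\emph{Step 2: the frequency function.} Put
\[
H=\|W\|^2+E^2,\qquad\Pi=\langle SW,W\rangle/H .
\]
Since $\|r\|\le2\sqrt H$ and $\delta N\ge1$,
\begin{equation}\label{Hprime}
\p_s\log H=2\Pi+O(\delta N).
\end{equation}
Regard $\mathbf W=(W,E)$ as an element of $L^2\oplus\mathbb C$, and let $S$ and $\beta$ act as zero on the second summand. Then $H=\|\mathbf W\|^2$ and $(S-\Pi)\mathbf W\perp\mathbf W$. For any real $c$, equation \eqref{Weq} gives
\[
H\,\p_s\Pi=\mathcal C(W)+2\|(S-\Pi)\mathbf W\|^2+2\re\big\langle(S-\Pi)\mathbf W,\,N(\beta-c)\mathbf W+r\big\rangle
\]
for almost every $s$. Let $\Var$ denote variance with respect to the probability measure
\[
H^{-1}\big(|W|^2\,\mathrm dy\,\mathrm dp+E^2\delta_{Z=0}\big),
\]
and take $c$ to be the mean of $\beta$. Lemma \ref{lemma_commutator} gives $\mathcal C(W)\ge-\frac3N\|SW\|^2-C\delta NH$, and $\|SW\|^2=\|(S-\Pi)\mathbf W\|^2+\Pi^2H$. Therefore
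\begin{equation}\label{Piprime}
\p_s\Pi\ge-\frac3N\Pi^2-2N^2\Var\beta-C\delta N .
\end{equation}

\emph{Step 3: the variance.} The Lipschitz bound on $\beta$ implies $\Var\beta\le C\delta^2\sum_j\Var Z_j$. By \eqref{conj},
\[
\p_{\mu_j}W=N(Z_j-iq_j')W,\qquad\text{where }q_j'=(\p_pZ_j)\cdot q .
\]
The operator $q_j'$ is symmetric and $\|[Z_j,q_j']\|\le C/N$. Hence
\[
\p_{\mu_j}H=2N\langle Z_jW,W\rangle,\qquad\p_{\mu_j}^2H=4N^2\|Z_jW\|^2+O(N)H .
\]
It follows that $\Delta_\mu\log H=4N^2\sum_j\Var Z_j+O(N)$. For small $\delta$, \eqref{Piprime} becomes
\begin{equation}\label{elliptic}
\p_s\Pi\ge-\frac3N\Pi^2-\delta\,\Delta_\mu\log H-C\delta N .
\end{equation}

\emph{Step 4: averaging over $\mu$.} Put $\mathcal M=H^{2/N}$ and $\mathcal J=\frac4N\Pi\mathcal M$. By \eqref{Hprime}, $\p_s\mathcal M=\mathcal J+O(\delta)\mathcal M$. By \eqref{Hprime} and \eqref{elliptic},
\[
\p_s\mathcal J\ge\frac{4\mathcal M}N\Big(\frac{\Pi^2}N-C\delta|\Pi|-\delta\Delta_\mu\log H-C\delta N\Big)\ge-2\delta\,\Delta_\mu\mathcal M-C\delta\mathcal M,
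\]
where we used $\mathcal M\Delta_\mu\log\mathcal M\le\Delta_\mu\mathcal M$. Integrate against a fixed smooth probability density compactly supported in $|\mu|<1$, and move $\Delta_\mu$ onto the density. Denote these averages by bars, and let $\mathcal M^*=\sup_{s,\mu}\mathcal M$. Then
\[
|\p_s\overline{\mathcal M}-\overline{\mathcal J}|\le C\delta\mathcal M^*,\qquad\p_s\overline{\mathcal J}\ge-C\delta\mathcal M^* .
\]
Thus $\overline{\mathcal M}$ is within $C\delta\mathcal M^*$ of a convex function on $[-1,1]$, and
\[
\overline{\mathcal M}(s)\le\max\big(\overline{\mathcal M}(1),\overline{\mathcal M}(-1)\big)+C\delta\mathcal M^* .
\]
Inserting \eqref{Wbounds} and the definition of $E$, we get
\[
[U]_1^{4/N}\le C_0\big(e^{-2R^2}+C\delta\big)[U]_{2R}^{4/N}+CG^{4/N}.
\]
Choose $R$ and then $\delta$ so that $2C_0(e^{-2R^2}+C\delta)\le8^{-4}$, and raise both sides to the power $N/4$.
\end{proof}

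\begin{proof}[Proof of Proposition \ref{prop_analytic}]
Fix $R$ and $\delta$ as in Lemmas \ref{lemma_smooth} and \ref{lemma_threeball}. Constants may now depend on $u$ and $f$. Choose a small ball $\mathcal O$ centered at $z(0)$ such that the orbits through $\overline{\mathcal O}$ satisfy the assumptions of the proposition and stay in the neighborhood of Lemma \ref{lemma_smooth}. For $z\in\mathcal O$, let $U_z$ be the function $U$ associated with the orbit $\varphi_s(z)$ and the scale $\ell(z)=\eps\operatorname{dist}(z,\p\mathcal O)$. We normalize all $L^2$ norms by the measure $\mathrm dx\,\mathrm dv$. Then
\[
\Theta_N=\sup_{z\in\mathcal O}[U_z]_1
\]
is finite by Lemma \ref{lemma_smooth}, if $\eps$ is small.

The flow is bi-Lipschitz. So for small $\eps$, at each time $s$ the set $|Z|\le2R$ associated with $z$ lies in $\varphi_s(\mathcal O)$. It is covered by a bounded number of the sets $|Z|<1$ associated with points $z'\in\mathcal O$ for which $\ell(z')\ge\ell(z)/2$. As $\p_p=\ell\p_v$, this gives $[U_z]_{2R}\le C2^N\Theta_N$. The quantity $G$ in Lemma \ref{lemma_threeball} is bounded uniformly in $z$ and $N$, because it only involves fixed polynomials with $L^2$ coefficients. Hence
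\[
\Theta_N\le C4^{-N}\Theta_N+C^N,
\]
and $\Theta_N\le2C^N$ for large even $N$. Taking $z=z(0)$ and $s=0$, we obtain $\|\p_v^\alpha u\|_{L^2}\le C^{|\alpha|+1}\alpha!$ in a fixed neighborhood of $z(0)$. Thus $u$ is holomorphic in $v$ with values in $L^2$.

To replace $L^2$ by $H^1$, let $w=\psi(x)u$ with a cutoff $\psi$. By the equation, $w_1=v\cdot\p_xw$ is holomorphic in $v$ with values in $L^2$. The Fourier transforms in $x$ satisfy $i(v\cdot\xi)\hat w=\hat w_1$. Let $B_\varrho$ be a small complex ball centered at $v(0)$, and let $v\in B_\varrho$. On one of the circles $v'=v+\lambda\xi/|\xi|$, with $|\lambda|=\varrho$ or $|\lambda|=3\varrho$, we have $|v'\cdot\xi|\ge\varrho|\xi|$. The maximum principle gives
\[
|\xi|\sup_{B_\varrho}|\hat w(\xi,\cdot)|\le C\|\hat w_1(\xi,\cdot)\|_{L^2(B_{5\varrho})}.
\]
Squaring and integrating in $\xi$ finishes the proof.
\end{proof}

\subsection{Unique continuation}

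The notation of the previous subsections is no longer in force. We first prove a weighted Bernstein inequality.

\begin{lemma}\label{lemma_bernstein}
Let $\tau,C_0\ge1$. Suppose that $w$ is holomorphic near the square $|\re y|,|\im y|\le1$ and bounded there by $Ke^{C_0\tau}$. Let $\psi$ be a real function on $[-1,1]$ with $\psi,|\psi'|,|\psi''|\le C_0\tau$. Then
\[
|(e^\psi w)'(0)|\le C\tau\sum_j\frac{|(e^\psi w)(y_j)|}{1+j^2}+CKe^{-\tau},
\]
where $C$ depends only on $C_0$, and the points $y_j\in(-1,1)$ depend only on $C_0$ and $\tau$.
\end{lemma}

\begin{proof}
Put $C_1=3C_0+1$, $\lambda=\pi\lceil C_1\tau\rceil$, and
\[
G(y)=w(y)\exp\big(\psi(0)+\psi'(0)y-C_1\tau y^2\big).
\]
Then $G'(0)=(e^\psi w)'(0)$ and $|G|\le e^\psi|w|$ on $[-1,1]$. On the boundary of the square we have $|\cos\lambda y|\ge ce^{\lambda|\im y|}$, so $|G(y)/\cos\lambda y|\le CKe^{-\tau}$ there. Apply the residue theorem to $G(y)/(y^2\cos\lambda y)$. The residue at $0$ is $G'(0)$. The residue at $y_j=(j+\frac12)\pi/\lambda$ is $\pm G(y_j)/(\lambda y_j^2)$.
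\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_holmgren}]
After a smooth change of coordinates we may assume that $x_0=0$, that $v_0^1=0$, and that $u$ is polynomial where $x^1<0$.

\smallskip
\emph{Step 1: lifting the equation.} On the space of triples $z=(x,e_1,e_2)\in\R^{3n}$, consider the Lipschitz vector fields of parallel transport
\[
X_j=e_j\cdot\p_x-\sum_{k=1}^2\Gamma(x)(e_j,e_k)\cdot\p_{e_k},\qquad j=1,2 .
\]
They preserve the measure $(\det g)^{3/2}\,\mathrm dx\,\mathrm de_1\,\mathrm de_2$, which we use in all inner products. By the symmetry of $\Gamma$, the commutator $[X_1,X_2]$ contains only derivatives in $e=(e_1,e_2)$, with bounded coefficients.

Let $z_0=(0,cv_0,\p_{x^1})$. If $c$ is large, homogeneity shows that
\[
w(z,\zeta)=\zeta^{m-1}u(x,e_1+e_2/\zeta)=\sum_{k\le m-1}w_k(z)\zeta^k
\]
is holomorphic, with values in $H^1_x$, for $|\zeta|>1/2$ and for $e$ in a complex neighborhood of its value at $z_0$. For large $\zeta>0$ we have $w=u(x,\zeta e_1+e_2)$. Hence
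\[
(X_2+\zeta X_1)w=f(x,\zeta e_1+e_2),
\]
and the right side is a polynomial in $\zeta$. Thus $w^-=\sum_{k\le-1}w_k\zeta^k$ satisfies
\[
(X_2+\zeta X_1)w^-=X_1w_{-1}\in L^2,\qquad w^-=0\ \text{ for }x^1<0 .
\]
We have $w_{-1}=\frac1{m!}(e_2\cdot\p_v)^mu(x,e_1)$. It is therefore enough to show that $w_{-1}=0$ near $z_0$.

For small $\delta>0$, introduce the coordinate $t=x^1/\delta^2$, and let $Y$ consist of the remaining coordinates of $z-z_0$ divided by $\delta$. Replace $X_j$ by $\delta^2X_j$, and put
\[
a=(t-2)^2-3-|Y|^2 .
\]
On $|t|\le3$, $|Y|\le5$ we have $X_2=\p_t+O(\delta)$ and $X_1=O(\delta)$, with errors measured in the Lipschitz norm. Consequently
\begin{equation}\label{abounds}
X_2^2a=2+O(\delta),\qquad|X_1a|+|X_1^2a|+|X_1X_2a|+|X_2X_1a|\le C\delta,\qquad[X_1,X_2]=O(\delta)\nabla_e .
\end{equation}
Here $\nabla_e$ is the gradient in those components of $Y$ that come from $e$. Below, $C$ is independent of $\delta$ and of a large parameter $\tau$. The constant $K$ may depend on $u$ and $\delta$, but not on $\tau$.

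Define
\[
J(z,\eta)=\int e^{-i\eta\zeta}w^-(z,\zeta)\,\mathrm d\zeta,
\]
integrating from $-1$ to $1$ along the upper unit semicircle. Put $D=i\p_\eta$ and $P=X_2+X_1D$. Then $P$ is skew-symmetric, $J=0$ for $t<0$, and
\begin{equation}\label{Jbounds}
PJ=2X_1w_{-1}\frac{\sin\eta}\eta\in L^2,\qquad
\|J(\cdot,\eta)\|_{H^1}+\|DJ(\cdot,\eta)\|_{H^1}\le
\begin{cases}K(1+|\eta|)^{-1},&\eta\le0,\\ Ke^\eta,&\eta\ge0.\end{cases}
\end{equation}
The main point is to prove that $J$ is square integrable in $(z,\eta)$ for $z$ near $z_0$.

\smallskip
\emph{Step 2: the weight.} Put
\[
\sigma=\eta-\tau a,\qquad r=\sqrt{\sigma^2+4\tau},\qquad q=\frac{\sigma+r}{2\tau}=\frac2{r-\sigma},\qquad\phi(\sigma)=-\int_0^\sigma q,\qquad\psi=\phi+\tfrac12\log q .
\]
Primes denote derivatives in $\sigma$. We have
\begin{equation}\label{qbounds}
q'=q/r\le1/\tau,\qquad q\ge1/r,\qquad|q''|\le Cq/r^2 .
\end{equation}
For $\sigma\ge0$ we have $\phi\le-\sigma^2/2\tau$. For $\sigma\le0$ we have $e^\phi\asymp r/\sqrt\tau$ and $e^{2\psi}\asymp r/\tau$.

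Consider the sets
\[
Q=\{0\le t\le2,\ |Y|\le4,\ -3\tau\le\eta\le8\tau\},\qquad Q_0=\{0\le t\le1,\ |Y|\le2,\ -\tau\le\eta\le6\tau\}.
\]
On $Q$ we have $q\le C$, $e^\phi\le C\sqrt\tau$ and $e^\psi\le C$. At points of $Q\setminus Q_0$ with $\eta\ge0$, either $a\le-2$, or $a\le1$ and $\eta\ge6\tau$. In both cases $\sigma\ge0$ and $\sigma^2/2\tau\ge\eta+\tau$, so that $e^{\phi+\eta}\le e^{-\tau}$.

Choose a fixed smooth function $\chi$ of $(t,Y,\eta/\tau)$, equal to one on $Q_0$ and supported in $|t|<2$, $|Y|<3$, $-2\tau<\eta<7\tau$. Put
\[
W=e^\phi\chi J,\qquad\tilde W=q^{1/2}W=e^\psi\chi J,\qquad P_\phi=e^\phi Pe^{-\phi}.
\]
The preceding bounds and \eqref{Jbounds} give
\begin{equation}\label{errors}
\|P_\phi W\|^2\le K\tau,\qquad\|e^\psi J\|_{L^2(Q\setminus Q_0)}\le K .
\end{equation}

Let $y$ be either $\eta/\tau$ or one of the components of $Y$ that come from $e$. Then $|\p_y\psi|+|\p_y^2\psi|\le C\tau$ on $Q$. For small $\delta$, the function $J$ is holomorphic in $y$ within distance $2$ of $Q$. It is bounded there by $e^{C\tau}$ times a fixed $L^2$ function of $x$, as one sees from the power series of $u$ in $v$. Apply Lemma \ref{lemma_bernstein} at each point of $\supp\chi$ and use Minkowski's inequality. We get
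\[
\|\p_y(e^\psi J)\|_{L^2(\supp\chi)}\le C\tau\|e^\psi J\|_{L^2(Q)}+K .
\]
Together with \eqref{errors}, this yields
\begin{equation}\label{band}
\|D\tilde W\|+\tau^{-1}\|\nabla_e\tilde W\|\le C\|\tilde W\|+K .
\end{equation}

\smallskip
\emph{Step 3: the Carleman estimate.} The operator
\[
S_1=[P,\sigma]=iX_1-\tau X_2a-\tau(X_1a)D
\]
is symmetric. For a smooth function $k(\sigma)$ one has
\begin{equation}\label{kcomm}
[P,k]=k'S_1-i\tau k''X_1a,\qquad[S_1,k]=-2i\tau k'X_1a .
\end{equation}
Since $\phi'=-q$, direct computation gives
\[
P_\phi=P-i\tau q^2X_1a+S,\qquad S=q^{1/2}S_1q^{1/2}.
\]
The following identities are computed for smooth $W$. They extend to our $W$ by density, since $W,DW\in H^1$ and the coefficients of $P$ and $S_1$ are Lipschitz. We have
\begin{equation}\label{identity}
\begin{split}
2\re\langle P_\phi W,SW\rangle={}&2\|SW\|^2-\langle[P,S_1]\tilde W,\tilde W\rangle\\
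&-2\re\langle[P,q^{1/2}]W,q^{-1/2}SW\rangle+\langle[S,-i\tau q^2X_1a]W,W\rangle .
\end{split}
\end{equation}
We estimate the last three terms. First,
\[
-[P,S_1]=\tau X_2^2a+\tau(X_1X_2a+X_2X_1a)D+\tau(X_1^2a)D^2+i[X_1,X_2].
\]
By \eqref{abounds} and \eqref{band},
\[
-\langle[P,S_1]\tilde W,\tilde W\rangle\ge(2-C\delta)\tau\|\tilde W\|^2-K\tau .
\]
Second, \eqref{kcomm} with $k=q^{1/2}$ gives
\[
q^{-1/2}[P,q^{1/2}]W=\frac{q'}{2q^2}SW+i\tau(X_1a)\Big(\frac{2k'^2}{k^2}-\frac{k''}k\Big)W .
\]
By \eqref{qbounds} we have $q'/q^2\le1$, and the coefficient of the last term is at most $C\delta\tau/r^2\le C\delta\sqrt{\tau q}$ in absolute value. Hence the third term on the right of \eqref{identity} is at least
\[
-\|SW\|^2-C\delta\sqrt\tau\,\|\tilde W\|\|SW\| .
\]
Finally,
\[
[S,-i\tau q^2X_1a]=\tau q\big(q^2X_1^2a-4\tau qq'(X_1a)^2\big)=O(\delta\tau q)\quad\text{on }Q .
\]
Fix $\delta$ small. Then \eqref{identity} and \eqref{errors} give
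\[
\tau\|\tilde W\|^2\le C\|P_\phi W\|^2+K\tau\le K\tau .
\]

Since $a(z_0)=1$, there is a neighborhood $\mathcal N$ of $z_0$, independent of $\tau$, in which $a\ge1/2$, $|t|\le1$ and $|Y|\le2$. For $z\in\mathcal N$ with $t\ge0$, and for $0\le\eta\le\tau/4$, we have $\chi=1$ and $-\tau\le\sigma\le-\tau/4$. Thus $e^\psi$ is bounded below there, and $\|J\|_{L^2(\mathcal N\times[0,\tau/4])}\le K$. Letting $\tau\to\infty$ and recalling \eqref{Jbounds}, we obtain $J\in L^2(\mathcal N\times\R)$.

\smallskip
\emph{Step 4: conclusion.} Since $u$ is real, the corresponding integral along the lower semicircle equals $\overline{J(z,-\eta)}$. Therefore
\[
J_0(z,\eta)=\oint_{|\zeta|=1}e^{-i\eta\zeta}w^-(z,\zeta)\,\mathrm d\zeta
\]
belongs to $L^2(\mathcal N\times\R)$. It satisfies $PJ_0=0$ and vanishes for $t<0$. By the Paley--Wiener theorem, $J_0$ is the Fourier transform of an $L^2$ function $j(z,\zeta)$ supported in $-1\le\zeta\le1$. This function solves the real transport equation $(X_2+\zeta X_1)j=0$ and vanishes for $t<0$. For $|\zeta|\le1$ we have $(X_2+\zeta X_1)t\ge1/2$, so Lemma \ref{lemma_transport} gives $j=0$ for $z$ near $z_0$. Hence $2\pi i\,w_{-1}=J_0(\cdot,0)=0$ near $z_0$.
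\end{proof}

\appendix

\section{Properties of geodesics}\label{sec_geodesics}

The vector field $X$ is locally Lipschitz. By the Picard--Lindel\"of theorem and Gr\"onwall's inequality, its flow is unique and locally bi-Lipschitz. In particular, composition with the flow preserves null sets and $L^2_{\mathrm{loc}}$. This justifies the definitions of $I_mf$ and of $u$ in \eqref{def_u}.

\begin{lemma}\label{lemma_transport}
Let $V$ be a real Lipschitz vector field with flow $\varphi_t$, and suppose that $w,Vw\in L^2_{\mathrm{loc}}$. Then $V(\chi w)=\chi Vw+(V\chi)w$ for Lipschitz $\chi$, and
\[
w\circ\varphi_t-w=\int_0^t(Vw)\circ\varphi_s\,\mathrm ds
\]
almost everywhere where the flow is defined.
\end{lemma}

\begin{proof}
By Friedrichs' lemma \cite[Lemma 17.1.5]{Hor3}, the mollifications $w_\eps$ satisfy $w_\eps\to w$ and $Vw_\eps\to Vw$ in $L^2_{\mathrm{loc}}$. Both identities hold for $w_\eps$ and pass to the limit.
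\end{proof}

\begin{lemma}\label{lemma_collar}
Let $(M,g)$ be simple. There is a bounded connected open set $M_1\supset M$ with the following properties. Every nonconstant geodesic leaves $M_1$ in finite time, and before doing so it meets $M$ in a compact interval, possibly empty. This interval is bounded locally uniformly in the initial vector. Some geodesics of $M_1$ miss $M$.
\end{lemma}

\begin{proof}
Let $\rho$ be a smooth defining function of $M$, negative in the interior. The function $X^2\rho$ involves $\Gamma$ but not its derivatives, so it is continuous. By strict convexity it is positive where $\rho=X\rho=0$ and $v\ne0$. After replacing $\rho$ by $e^{C\rho}-1$ with $C$ large, we have $X^2\rho\ge c|v|^2$ in a collar $\{0\le\rho\le\eps\}$ of $M$. Let $M_1$ be the union of $M$ and the part $\rho<\eps$ of this collar.

Along a geodesic in the collar, $\rho$ is uniformly convex. Thus a geodesic that has left $M$ does not return before leaving $M_1$, and together with (ii) this proves the first assertion. The conditions $\rho>0$, $X\rho>0$ at a given time are open in the initial vector. This and its time reversed version give the local bound. A geodesic tangent to $\{\rho=\eps/2\}$ misses $M$.
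\end{proof}

\end{document}
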